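\documentclass[11pt, reqno]{amsart}
\usepackage[left=3cm, right=3cm, top=2.5cm, bottom=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm, esint, enumerate}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PX}{\mathbf P_X}
\newcommand{\nodal}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cNS}{c_{\mathrm{NS}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
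\DeclareMathOperator{\Rea}{Re}

\title[Nodal count asymptotics for a Robin problem]{The Bogomolny--Schmit nodal count law for a Robin problem on the square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nodal counts for the Robin Laplacian on a square, with a Robin parameter supported on one side. For each $\beta<1/2$ we construct parameters of class $C^{1,\beta}$ such that, in every eigenbasis and along a set of indices of density one, the eigenfunctions converge locally to Berry's Gaussian random wave and the $k$-th eigenfunction has $(4\pi\cNS+o(1))k$ nodal domains, where $\cNS$ is the Nazarov--Sodin constant. This is the asymptotic law predicted for chaotic billiards. We also show that the exponent $1/2$ is optimal for convergence to the random wave: for $\beta>1/2$, it fails for every non-zero parameter and every eigenbasis.
\end{abstract}

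\maketitle

\section{Introduction}
Let $\Omega$ be a bounded Lipschitz domain in the plane and let $h$ be a bounded real function on $\partial\Omega$. With $\Delta$ the positive Laplacian and $\nu$ the exterior normal, the Robin problem reads
\begin{equation}\label{eq:robin}
\begin{cases}
\Delta u=\mu u&\text{in }\Omega,\\
\partial_\nu u+hu=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
We list its eigenvalues $\mu_k=\mu_k(\Omega,h)$ in increasing order, with multiplicity. By an \emph{eigenbasis} we mean an orthogonal basis $(u_k)$ of corresponding real eigenfunctions, normalised by $\fint_\Omega u_k^2=1$. The nodal count $\nodal_\Omega^h(k)$ is the number of components of $\{u_k\neq0\}$.

Courant's theorem gives $\nodal_\Omega^h(k)\le k$. For the Dirichlet condition, Pleijel \cite{Pl} showed that the upper limit of the ratio of the nodal count to $k$ is at most $0.691\ldots$ This constant was lowered in \cite{Bo15,St} and, as a consequence of the honeycomb theorem for spectral partitions, in \cite{Hon}. Pleijel's bound was extended to the Neumann and Robin problems in \cite{Po,Le,HS,DFV}. Gittins, Hassannezhad, L\'ena and Sher \cite{GHLS} established it, in an improved form, for every Lipschitz domain and every bounded $h$.

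These are upper bounds, and the actual size of the nodal count is much less well understood. Berry \cite{Be} conjectured that the eigenfunctions of a chaotic billiard look, at the scale of the wavelength, like the centred Gaussian field $F$ on $\R^2$ with covariance
\[
\E\,F(w)F(w')=J_0(|w-w'|).
\]
Precise formulations are given in \cite{ABL,In}. Nazarov and Sodin \cite{NS09,NS16} proved that the expected number of nodal domains of $F$ inside a large disc, divided by the area of the disc, converges to a constant $\cNS>0$. In view of Weyl's law, the prediction of Blum, Gnutzmann and Smilansky \cite{BGS} and of Bogomolny and Schmit \cite{BS} then takes the form
\begin{equation}\label{eq:BS}
\frac{\nodal_\Omega^h(k)}{k}\longrightarrow4\pi\cNS .
\end{equation}
We call \eqref{eq:BS} the Bogomolny--Schmit law. Numerically $4\pi\cNS\approx0.0589$ \cite{BK}; the closed formula suggested in \cite{BS} plays no role here.

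The rigorous instances of \eqref{eq:BS} rely on the freedom to choose a function in a large eigenspace. Nazarov and Sodin choose it at random on the sphere. On the square torus, Bourgain \cite{Bo14} and Buckley and Wigman \cite{BW} choose Fourier coefficients of roughly equal size; see also \cite{Sa,In}. Other eigenbases of the same operators violate \eqref{eq:BS}. Random perturbations have been used to obtain equidistribution for non-local operators \cite{CG}, and Gaussian limits for propagated Lagrangian states \cite{IV}. To our knowledge, no boundary value problem for the Euclidean Laplacian was known in which \eqref{eq:BS}, or Berry's prediction, holds for almost all members of every eigenbasis.

We show that the Robin problem on the square $\Omega=(0,\pi)^2$ provides such examples. For every $\beta\in(0,1/2)$ there is an arbitrarily small $h\in C^{1,\beta}(\partial\Omega)$, supported on one side, such that in every eigenbasis both Berry's prediction and \eqref{eq:BS} hold along a set of indices of density one (see Theorem \ref{thm:main}). Thus the nodal statistics proposed in \cite{BGS} as a signature of chaos can occur in an integrable billiard. We also find the regularity at which Berry's prediction breaks down: it fails for every non-zero $h\in C^{1,\beta}(\partial\Omega)$ supported on one side as soon as $\beta>1/2$ (see Theorem \ref{thm:sharp}).

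The Robin parameter splits the arithmetic multiplicities of the Neumann spectrum. For constant parameters this splitting was studied by Rudnick and Wigman \cite{RW}. For variable parameters we show that it is governed by an explicit matrix, up to an error made small by a cancellation at second order. We then choose $h$ at random in such a way that this matrix is, for almost every Neumann eigenvalue, essentially a sparse Wigner matrix. The construction exploits the large fluctuations of the multiplicities. The Gaussian limit follows from a variant of Bourgain's derandomisation \cite{Bo14}.

We stress that our parameters are specially designed, that we make no claim about the exceptional indices, and that the conjectures for chaotic billiards are not addressed.

\section*{Plan of the paper}
In Section \ref{sec:red}, we reduce the Robin problem near a typical Neumann eigenvalue to a matrix problem. In Section \ref{sec:main}, we construct the Robin parameter and prove the Gaussian limit and the law \eqref{eq:BS}. Section \ref{sec:sharp} treats smoother parameters. The facts about lattice points on circles that we need are stated in Proposition \ref{prop:arith} and proved in the Appendix.

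\section{Robin eigenfunctions near a typical Neumann eigenvalue}\label{sec:red}

From now on $\Omega=(0,\pi)^2$, with coordinates $z=(x,y)$, and $h$ vanishes outside the side $\Gamma=[0,\pi]\times\{0\}$. We identify $h|_\Gamma$ with its even $2\pi$-periodic extension $\sum_{n\in\Z}\hat h(n)e^{inx}$. With $\langle n\rangle=1+|n|$, we write $h\in H^\alpha$ if $\sum\langle n\rangle^{2\alpha}|\hat h(n)|^2<\infty$.

\subsection{Typical circles}
The Neumann eigenvalues $m_k=\mu_k(\Omega,0)\sim4k/\pi$ are the numbers $a^2+b^2$ with $a,b\in\Z_{\ge0}$. For such a number $m$ we set
\[
R=\sqrt m,\qquad\cE_m=\{\xi\in\Z^2:|\xi|^2=m\},\qquad r(m)=\#\cE_m,\qquad N=r(m)/4 .
\]
Let $S=S_m$ be the set of first coordinates of the points of $\cE_m$, and $S^+$ the set of its positive elements. If $m$ is not a square, then $\#S^+=N$ is the multiplicity of $m$. For $a\in S$ we write $b_a=\sqrt{m-a^2}$, and for $a\in S^+$ we write $(a,b_a)=R(\cos\theta_a,\sin\theta_a)$. We also put
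\[
\fn_a=\sum_{b\ge0}\frac1{|a^2+b^2-m|}\quad(a\in\Z\setminus S),\qquad\fn_a=0\quad(a\in S).
\]
A tuple in $\cE_m^\ell$ is a \emph{minimal relation} if its sum vanishes but no proper non-empty subsum does. Let $\nu_\ell(m)$ be the largest number of minimal relations of length $\ell$ having the same first entry.

Let $\PX$ be the law of $m=|\xi|^2$, where $\xi$ is uniformly distributed among the non-zero lattice points with $|\xi|^2\le X$. A set $\cM$ is \emph{typical} if $\PX(\cM)\to1$ as $X\to\infty$. Equivalently, $\{k:m_k\in\cM\}$ has density one. By a diagonal argument, countably many quantities that tend to zero in $\PX$-probability tend to zero along a single typical set. We use this freely, together with its analogue for sets of indices.

\begin{prop}\label{prop:arith}
Let $\omega:\Z\to[0,\infty)$ be summable. There is a typical set $\cM$ of non-squares such that the following hold as $m\to\infty$ in $\cM$.
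\begin{enumerate}[a)]
\item $N\to\infty$, $N\le\log R$, and the points $\xi/R$, $\xi\in\cE_m$, equidistribute on the unit circle.
\item Distinct elements of $S$ differ by at least $R(\log R)^{-4}$. If four elements of $S$ have sum zero, then they cancel in pairs.
\item $\sup_a\fn_a\to0$.
\item $\sum_{a\in S}\sum_{n}\omega(n)\fn_{a+n}\le R^{-1+o(1)}$ and $\sum_{0\ne n\in S-S}\omega(n)\le R^{-1+o(1)}$.
\item For fixed $\ell$ and $q\in\Z^2\setminus\{0\}$, eventually $q$ is not a sum of $\ell$ elements of $\cE_m$.
\end{enumerate}
Moreover:
\begin{enumerate}[a)]\setcounter{enumi}{5}
\item For each $\ell$, $\limsup_{X\to\infty}\PX(\nu_\ell(m)>A)\to0$ as $A\to\infty$.
\item For each $A$, $\sup_{t\in\R}\PX(|\log N-t|\le A)\to0$ as $X\to\infty$.
\item For $n\neq0$ and $\eps>0$, $\#\{m\le X:n\in S_m-S_m\}\le C_\eps X^{1/2+\eps}$.
\end{enumerate}
\end{prop}

Since $\pm b_a\in S$, part b) implies $b_a\ge R^{1-o(1)}$ for all $a\in S$.

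\subsection{Reduction to a matrix}
Let $M=M(h,m)$ be the symmetric $N\times N$ matrix
\[
M_{aa'}=\hat h(a-a')+\hat h(a+a'),\qquad a,a'\in S^+ .
\]

\begin{prop}\label{prop:red}
Let $h\in H^\alpha$ with $\alpha>1/2$, and let $(u_k)$ be an eigenbasis. For $m$ in a typical set $\cM$ as in Proposition \ref{prop:arith}, the $N$ indices $k$ with $m_k=m$ carry unit vectors $v_k\in\R^{S^+}$ such that, as $m\to\infty$:
\begin{enumerate}[(i)]
\item $|\mu_k-m|\le\|h\|_\infty+1$ and $\|u_k-\psi_k\|_{L^2(\Omega)}\le R^{-1+o(1)}$, where
\[
\psi_k=2\sum_{a\in S^+}v_k(a)\cos(ax)\cos(b_ay);
\]
\item $\sum_{k:\,m_k=m}v_kv_k^{T}=I+o(1)$ in operator norm;
\item if $\alpha\le3/2$, then $\big\|\big(M-\frac\pi2(\mu_k-m)\big)v_k\big\|\le R^{-1-2\alpha/3+o(1)}$.
\end{enumerate}
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:arith} with $\omega(n)=\langle n\rangle^{2\alpha}|\hat h(n)|^2+\langle n\rangle^{-1}\log^{-2}(2+|n|)$. Then
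\begin{equation}\label{eq:omega}
|\hat h(n)|^2\le\omega(n)\langle n\rangle^{-2\alpha},\qquad|\hat h(n)|\le\omega(n)\langle n\rangle^{1/2-\alpha}\log(2+|n|).
\end{equation}
Put $L=\|h\|_\infty+1$. Let $u$ be an eigenfunction with eigenvalue $\mu=m+\delta$, where $m\in\cM$ is large and $|\delta|\le L$. The estimates below are uniform in $\delta$, and remain uniform when $h$ is replaced by $th$ with $0\le t\le1$.

\smallskip
\noindent\textbf{Step 1. An equation on the boundary.}
Expand $u=\sum_{a\in\Z}u^a(y)e^{iax}$ with $u^{-a}=u^a$, and let $f_a=u^a(0)$. Then $f\in\ell^2(\Z)$, and $h$ acts on $\ell^2(\Z)$ by convolution with $\hat h$, with norm $\|h\|_\infty$. Setting $\zeta_a=\sqrt{\mu-a^2}$, the weak form of \eqref{eq:robin} gives
\[
-(u^a)''=\zeta_a^2u^a,\qquad(u^a)'(\pi)=0,\qquad(u^a)'(0)=(hf)_a .
\]
For $a\notin S$, Proposition \ref{prop:arith} c) gives $|\mu-a^2-b^2|\ge\frac12|m-a^2-b^2|>0$ for all $b$. Hence
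\begin{equation}\label{eq:off}
u^a(y)=\frac{(hf)_a}{\pi}\sum_{b\in\Z}\frac{e^{iby}}{\mu-a^2-b^2},\qquad f_a=G_a(hf)_a,\qquad G_a:=\frac{\cot\pi\zeta_a}{\zeta_a},
\end{equation}
and $|G_a|\le2\fn_a$. We put $G_a=0$ for $a\in S$, and regard $G$ and $\fn$ as diagonal operators. For $a\in S$ we have $\zeta_a=b_a+\delta/(2b_a)+O(b_a^{-3})$, so that
\begin{equation}\label{eq:on}
u^a(y)=f_a\big(\cos(b_ay)+O(b_a^{-1})\big),\qquad(hf)_a=\zeta_a\tan(\pi\zeta_a)f_a=\Big(\frac\pi2\delta+e_a\Big)f_a,
\end{equation}
with $|e_a|\le Cb_a^{-2}$.

Let $P$ be the coordinate projection onto $S$, and let $K=GhP$. By \eqref{eq:off}, $f=Pf+Ghf$, and $\|Gh\|\le1/2$ for large $m$. Thus
\[
f=Pf+(1-Gh)^{-1}KPf .
\]
In particular $Pf\neq0$, since otherwise $u^a(0)=(u^a)'(0)=0$ for all $a$. Substituting in \eqref{eq:on} gives
\begin{equation}\label{eq:schur}
\Big(\frac\pi2\delta+e\Big)Pf=\Big(PhP+PhGhP+K^*h(1-Gh)^{-1}K\Big)Pf .
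\end{equation}

\smallskip
\noindent\textbf{Step 2. Proof of (i) and (ii).}
By \eqref{eq:omega} and Proposition \ref{prop:arith} d),
\begin{equation}\label{eq:K}
\|K\|\le2\|\fn hP\|\le2\sum_{a\in S}\sum_n|\hat h(n)|\fn_{a+n}\le R^{-1+o(1)} .
\end{equation}
Therefore \eqref{eq:schur} implies $\frac\pi2|\delta|\le\|h\|_\infty+o(1)$, so that $|\delta|\neq L$. If $m_k=m$, the continuous function $t\mapsto\mu_k(\Omega,th)-m$ on $[0,1]$ starts at $0$ and never takes the values $\pm L$. Hence $|\mu_k-m|<L$, and Step 1 applies to $u_k$.

By \eqref{eq:off}, $\|u^a\|_{L^2}\le C\fn_a|(hf)_a|$ for $a\notin S$. By \eqref{eq:K},
\[
\|\fn hf\|\le\|\fn hP\|\,\|Pf\|+\|\fn h\|\,\|f-Pf\|\le R^{-1+o(1)}\|Pf\| .
\]
Together with \eqref{eq:on}, this proves (i), with $v_k$ the normalisation of $(f_a)_{a\in S^+}$. The functions $2\cos(ax)\cos(b_ay)$ are orthogonal and have mean square one. So $\langle v_k,v_l\rangle=\delta_{kl}+O(R^{-1+o(1)})$, and (ii) follows because $N\le\log R$.

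\smallskip
\noindent\textbf{Step 3. Proof of (iii).}
On even sequences, $PhP$ acts as $M$. In \eqref{eq:schur}, both $e$ and the last operator have norm at most $R^{-2+o(1)}$. It remains to bound the entries of $W=PhGhP$.

If $a\ne a'$ lie in $S$, then for each $c$ one of $|a-c|$ and $|c-a'|$ is at least $R^{1-o(1)}$. Since $|\hat h(n)|\le C\langle n\rangle^{-\alpha}$, the estimate \eqref{eq:K} gives
\begin{equation}\label{eq:Woff}
|W_{aa'}|\le2\sum_c|\hat h(a-c)|\,\fn_c\,|\hat h(c-a')|\le R^{-1-\alpha+o(1)} .
\end{equation}
On the diagonal, $W_{aa}=\sum_n|\hat h(n)|^2G_{a+n}$. For $0<\kappa\le1/3$, \eqref{eq:omega} gives
\begin{equation}\label{eq:Wtail}
\sum_{|n|>R^\kappa}|\hat h(n)|^2|G_{a+n}|\le R^{-1-2\alpha\kappa+o(1)} .
\end{equation}
In the remaining terms, $n$ and $-n$ almost cancel. Let $1\le n\le R^{1/3}$, so that $a\pm n\notin S$. Write $b=b_a$, and use the subscripts $\pm$ for $a\pm n$. Then
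\begin{equation}\label{eq:zeta}
\zeta_\pm=\sqrt{b^2\mp2an-n^2+\delta}=b\mp\frac{na}b+O\big(n^2R^{-1+o(1)}\big),
\end{equation}
\begin{equation}\label{eq:pair}
G_++G_-=\frac{\sin\pi(\zeta_++\zeta_-)}{\zeta_+\sin\pi\zeta_+\sin\pi\zeta_-}+G_-\,\frac{\zeta_+-\zeta_-}{\zeta_+} .
\end{equation}
The terms with $0\le b\le R$ in the definition of $\fn_\pm$ show that $\fn_\pm\ge1/(4R)$. Consequently $|\sin\pi\zeta_\pm|^{-1}\le1+\zeta_\pm|G_\pm|\le CR\,\fn_\pm$. As $b$ is an integer, \eqref{eq:zeta} and \eqref{eq:pair} yield
\[
|G_++G_-|\le n^2\,\fn_+\fn_-\,R^{o(1)} .
\]
Using \eqref{eq:omega} and Proposition \ref{prop:arith} d) once more, we obtain for $\alpha\le3/2$
\[
\sum_{1\le n\le R^{1/3}}|\hat h(n)|^2|G_++G_-|\le R^{(3-2\alpha)/3+o(1)}\Big(\sum_n\omega(n)\fn_{a+n}\Big)^2\le R^{-1-2\alpha/3+o(1)} .
\]
Combined with \eqref{eq:Woff}, and with \eqref{eq:Wtail} for $\kappa=1/3$, this proves (iii).
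\end{proof}

We can also write $\psi_k=\sum_{\xi\in\cE_m}c_\xi e^{i\xi\cdot z}$, with $c_{(\pm a,\pm b_a)}=v_k(a)/2$. The distribution of directions in $\psi_k$ is the probability measure
\[
\sigma_k=\sum_{\xi\in\cE_m}c_\xi^2\,\delta_{\xi/R}
\]
on the unit circle. It is symmetric about both axes. Hence $\sigma_k$ tends to the uniform measure if and only if $\sum_{a\in S^+}v_k(a)^2\cos(2l\theta_a)\to0$ for every $l\ge1$.

\section{The Bogomolny--Schmit law for the Robin problem on the square}\label{sec:main}

We formulate Berry's prediction in the manner of \cite{In}. Let $U\subset\Omega$ have positive measure, let $z$ be uniformly distributed in $U$, and put
\[
F_k(w)=u_k\big(z+w/\sqrt{\mu_k}\big).
\]
This random function is defined on a given disc $\overline{B_\rho}=\{|w|\le\rho\}$ with probability tending to one. On the remaining event we set it equal to zero.

\begin{defi}
An eigenbasis has \emph{Berry's property} along an infinite set $\cK$ of indices if, for all $U$ and $\rho$, the field $F_k$ converges in law to $F$ in $C(\overline{B_\rho})$ as $k\to\infty$ in $\cK$.
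\end{defi}

By interior elliptic estimates, the convergence then holds in every $C^j(\overline{B_\rho})$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $0<\beta<1/2$. There is an even $2\pi$-periodic function $h_*$ of class $C^{1,\beta}$ with the following property. Let $h_0\in C^2([0,\pi])$ and $\lambda\in\R\setminus\{0\}$, and let $h=h_0+\lambda h_*$ on $\Gamma$ and $h=0$ elsewhere. Then for every eigenbasis of \eqref{eq:robin} there is a set $\cK$ of density one along which Berry's property holds and
\[
\lim_{k\to\infty,\ k\in\cK}\frac{\nodal_\Omega^h(k)}k=4\pi\cNS .
\]
\end{thm}

\begin{rem}
These parameters are dense in $C(\Gamma)$, and they include non-negative ones. If $h_0=c_1+c_2\cos x$ is chosen so that $h(0)=h(\pi)=0$, then $h$ is of class $C^{1,\beta}$ on all of $\partial\Omega$ with respect to arclength. Its norm is then proportional to $|\lambda|$.
\end{rem}

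We first explain the construction. We want the eigenvectors of $M$ to be spread evenly over the circle. This would be the case if the Fourier coefficients entering $M$ were independent and identically distributed. However, these coefficients have to decay. A decay like $n^{-s}$ favours the entries joining nearby points of the circle, by an amount that depends on their direction.

We therefore let the coefficients take only a widely spaced set of sizes, and let the \emph{proportion} of coefficients of each size fade out very slowly with $n$. A circle with $N$ points is then governed by the largest size that occurs with proportion much more than $1/N$. The only bad case is that some size occurs with proportion comparable to $1/N$, and this is rare because $\log N$ does not concentrate.

\subsection{Construction of the Robin parameter}
Fix $s\in(\frac32+\beta,2)$. For $t\ge3$ and $j\in\Z$, put
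\[
\tau(t)=\sqrt{\log t},\qquad p_j(t)=\exp\Big(-\sqrt{\tau(t)}\,\max\{\tau(t)-j,0\}\Big),\qquad\eta_j=e^{-s(j+1)^2}.
\]
Let $\epsilon_n$ and $U_n$, $n\ge3$, be independent, with $\epsilon_n$ uniform in $\{\pm1\}$ and $U_n$ uniform in $(0,1)$. Let $J_n$ be the least integer $j\ge\tau(n)-1$ such that $U_n\le p_j(n)$. We define
\[
h_*(x)=2\sum_{n\ge3}\epsilon_n\eta_{J_n}\cos(nx).
\]
Since $J_n+1\ge\tau(n)$, we have $|\hat h_*(n)|\le n^{-s}$. Conditionally on $(U_n)$, Khintchine's inequality gives $\E|h_*'(x)-h_*'(x')|^p\le C_{p,\beta'}|x-x'|^{p\beta'}$ for all $p\ge 2$ and $\beta'<s-\frac32$. By Kolmogorov's criterion, $h_*\in C^{1,\beta}$ almost surely. We will show that almost every $h_*$ satisfies Theorem \ref{thm:main}.

Write $M_*=M(h_*,m)$, and let $\|\cdot\|_\HS$ be the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:dec}
Along a deterministic typical set, there are numbers $\Theta\ge R^{-s-o(1)}$ and $d\to\infty$, and a decomposition $M_*=\Theta(A+A'+A'')$ into symmetric matrices, such that:
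\begin{enumerate}[(i)]
\item $A$ has zero diagonal, and its entries above the diagonal are independent and identically distributed, with a symmetric law of variance $1/N$ supported in $[-\sqrt{2/d},\sqrt{2/d}]$;
\item $\E\|A'\|_\HS^2=o(N)$;
\item uniformly in $a$, the row $a$ of $A''$ is non-zero with probability $o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tau=\tau(R)$ and $p_i=p_i(R)$. Let $j$ be the least integer with $Np_j\ge1$, and put $d=Np_j$. Since $N\le\tau^2$, we have $\tau-o(1)\le j<\tau+1$. In particular $\eta_j=R^{-s-o(1)}$.

If $R(\log R)^{-4}\le t\le R(\log R)^4$, then $|\tau(t)-\tau|\le C\tau^{-1}\log\tau$. Hence
\begin{equation}\label{eq:flat}
p_i(t)=(1+o(1))\,p_i\qquad\text{for }|i-\tau|\le3 .
\end{equation}
We first apply \eqref{eq:flat} with $t=\sqrt X$ and $X/\log X\le m\le X$. It shows that $\log p_j$ and $\log p_{j-1}$ lie within $o(1)$ of a bounded number of values depending only on $X$. By Proposition \ref{prop:arith} g), both $|\log(Np_j)|$ and $|\log(Np_{j-1})|$ tend to infinity in $\PX$-probability. So, along a typical set,
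\begin{equation}\label{eq:deg}
d=Np_j\to\infty,\qquad Np_{j-1}\to0 .
\end{equation}

Now let $n$ be a positive element of $S-S$. By Proposition \ref{prop:arith} b), \eqref{eq:flat} applies with $t=n$. Moreover $j\ge\tau(n)-1$, so $J_n\le j$ if and only if $U_n\le p_j(n)$, while $J_n<j$ implies $U_n\le p_{j-1}(n)$. We split $\hat h_*(n)/\eta_j=x_n+x_n'+x_n''$, where
\[
x_n=\epsilon_n\mathbf 1_{\{U_n\le p_j\}},\qquad x_n''=\epsilon_n\frac{\eta_{J_n}}{\eta_j}\mathbf 1_{\{J_n<j\}} .
\]
By \eqref{eq:flat} and \eqref{eq:deg}, $x_n''\neq0$ with probability $o(1/N)$. Since $\eta_{j+1}/\eta_j\le e^{-\tau}$, we also have
\[
\E\,(x_n')^2\le2|p_j(n)-p_j|+2p_{j-1}(n)+2e^{-2\tau}=o(p_j).
\]
Let $\Theta=\eta_j\sqrt{2d}$, and let $A_{aa'}=(x_{|a-a'|}+x_{a+a'})/\sqrt{2d}$ for $a\ne a'$. By Proposition \ref{prop:arith} b), the numbers $a\pm a'$ with $a>a'$ in $S^+$ are all distinct. This gives (i). Let $A''$ collect all the contributions of the $x_n''$, which gives (iii). The rest, $A'$, is formed from the $x_n'$ and the diagonal terms $x_{2a}$. Thus $\E\|A'\|_\HS^2\le Cd^{-1}\big(N^2o(p_j)+Np_j\big)=o(N)$.
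\end{proof}

\subsection{Distribution of the Fourier coefficients}
The next lemma is a standard form of Wigner's law. We recall the short proof.

\begin{lemma}\label{lem:wig}
For $A$ as in Lemma \ref{lem:dec} and fixed $t$, the quantity $\varrho(t)=\E|(e^{itA})_{aa}|^2$ tends to $|\chi(t)|^2$, where $\chi$ is the characteristic function of the semicircle law.
\end{lemma}

\begin{proof}
Expand $\E\,(A^p)_{aa}(A^q)_{aa}$ as a sum over pairs of closed walks starting at $a$. A pair contributes only if it uses each of its edges at least twice. Pairs with $v$ vertices and $e$ edges contribute $O(N^{v-1-e}d^{\,e-(p+q)/2})$. So only trees with every edge used exactly twice survive in the limit. A closed walk uses each edge of a tree an even number of times, and hence the two walks meet only at $a$. The limit is therefore the product of the $p$-th and $q$-th moments of the semicircle law. It follows that the spectral measure of $A$ at $a$ converges in probability to that law.
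\end{proof}

Since $s<2$, we can fix $s'$ with $s<s'<(2s+2)/3<2$. For $m$ not a square, call a family of $N$ unit vectors $v_i\in\R^{S^+}$ \emph{admissible} if
\[
\sum_iv_iv_i^T\le2I\qquad\text{and}\qquad\min_{E\in\R}\|(M_*-E)v_i\|\le R^{-s'}\quad\text{for all }i .
\]
Taking suprema over admissible families, define
\[
V_0(m)=\sup\frac1N\sum_i\|v_i\|_{\ell^4}^2,\qquad V_l(m)=\sup\frac1N\sum_i\Big|\sum_av_i(a)^2\cos(2l\theta_a)\Big|\quad(l\ge1).
\]
For squares we put $V_l(m)=0$. These random variables take values in $[0,1]$.

\begin{prop}\label{prop:qe}
Almost surely, there is a typical set along which $V_l(m)\to0$ for every $l\ge0$.
\end{prop}

\begin{proof}
We use the time averaging argument from the proof of Shnirelman's theorem \cite{Sh}. In Steps 1 and 2, $m$ tends to infinity in the typical set of Lemma \ref{lem:dec}.

\smallskip
\noindent\textbf{Step 1. Admissible vectors are approximate eigenvectors of $A$.}
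Let $(v_i)$ be admissible. Choose $E_i$ with $\|(A+A'+A''-E_i)v_i\|\le\eps_m$, where $\eps_m=R^{-s'}/\Theta\to0$. Let $\Pi$ be the projection onto the coordinates at which the row of $A''$ vanishes, and let $\Pi^\perp=I-\Pi$. Since $\Pi A''=0$,
\[
\|Av_i-E_i\Pi v_i\|\le y_i:=\eps_m+\|A'v_i\|+\|\Pi^\perp Av_i\| .
\]
We claim that
\[
r_i:=\min_E\|(A-E)v_i\|\le2y_i+2\|\Pi^\perp v_i\|\,\|Av_i\| .
\]
If $\|\Pi^\perp v_i\|>1/2$, take $E=0$. Otherwise $|E_i|\le2(\|Av_i\|+y_i)$, and we take $E=E_i$.

For any matrix $B$ we have $\sum_i\|Bv_i\|^2\le2\|B\|_\HS^2$. So the Cauchy--Schwarz inequality gives
\[
\frac1N\sum_ir_i\le\mathcal R:=2\eps_m+\frac3{\sqrt N}\big(\|A'\|_\HS+\|\Pi^\perp A\|_\HS\big)+\frac4N\|\Pi^\perp\|_\HS\|A\|_\HS .
\]
The norm of each row of $A$ has fourth moment at most $1+2/d$. By Lemma \ref{lem:dec} (iii), it follows that $\E\|\Pi^\perp A\|_\HS^2=o(N)$. Also $\E\|\Pi^\perp\|_\HS^2=o(N)$ and $\E\|A\|_\HS^2\le N$. Hence $\E\mathcal R\to0$.

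\smallskip
\noindent\textbf{Step 2. $\E V_l(m)\to0$.}
Let $Y$ be a real diagonal matrix with $\|Y\|\le1$, and let $Y_T=\frac1T\int_0^Te^{-itA}Ye^{itA}\,dt$. For a suitable $E$ we have $\|e^{itA}v_i-e^{itE}v_i\|\le|t|r_i$. Therefore
\begin{equation}\label{eq:avg}
|\langle v_i,Yv_i\rangle|\le\|Y_Tv_i\|+2Tr_i .
\end{equation}
The law of $A$ is invariant under permutations of $S^+$. So $\E|(e^{itA})_{aa'}|^2=(1-\varrho(t))/(N-1)$ for $a\ne a'$, and
\[
\frac1N\,\E\|Y_T\|_\HS^2\le\frac1{T^2}\int_0^T\!\!\int_0^T\varrho(t-t')\,dt\,dt'+2\Big(\frac{\Tr Y}N\Big)^2 .
\]
For $l\ge1$, take $Y_{aa}=\cos(2l\theta_a)$. Then $\Tr Y=o(N)$ by Proposition \ref{prop:arith} a). Averaging \eqref{eq:avg} over $i$ gives $V_l(m)\le\sqrt{2/N}\,\|Y_T\|_\HS+2T\mathcal R$. By Lemma \ref{lem:wig},
\[
\limsup_{m\to\infty}\E V_l(m)\le\Big(\frac2{T^2}\int_0^T\!\!\int_0^T|\chi(t-t')|^2\,dt\,dt'\Big)^{1/2}.
\]
The right-hand side tends to zero as $T\to\infty$.

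For $l=0$, let the $Y_{aa}$ be independent random signs, independent of $h_*$. Then $\E_Y\langle v_i,Yv_i\rangle^2=\|v_i\|_{\ell^4}^4$ and $\E_Y(\Tr Y)^2=N$. Taking the $L^2$ norm in $Y$ of \eqref{eq:avg}, we get $V_0(m)\le(\frac2N\E_Y\|Y_T\|_\HS^2)^{1/2}+2T\mathcal R$, and we conclude in the same way.

\smallskip
\noindent\textbf{Step 3. Almost sure convergence.}
Let $Z_X=\sum_{m\le X}r(m)V_l(m)$. By Step 2, $\E Z_X=o(X)$. The variable $V_l(m)$ depends only on the pairs $(\epsilon_n,U_n)$ with $n\in S_m-S_m$. So $Z_X$ depends on at most $2\sqrt X$ independent pairs. By Proposition \ref{prop:arith} h) and the bound $r(m)\le C_\eps m^\eps$, changing one pair changes $Z_X$ by $O(X^{1/2+\eps})$. The Efron--Stein inequality gives $\operatorname{Var}Z_X=O(X^{3/2+2\eps})$. By the Borel--Cantelli lemma, $Z_X=o(X)$ almost surely along the powers of two, and hence for all $X$ by monotonicity. Thus $V_l(m)\to0$ in $\PX$-probability.
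\end{proof}

\subsection{The Gaussian limit}
Let $\widetilde F_k(w)=\psi_k(z+w/\sqrt{\mu_k})$, with the same random point $z$ as in $F_k$. By Fubini's theorem, $F_k$ and $\widetilde F_k$ are bounded in probability in $L^2(B_{2\rho})$. By Proposition \ref{prop:red} (i), their difference tends to zero in probability in that space. Both fields solve Helmholtz equations with bounded eigenvalues, so they are bounded in probability in $C^1(\overline{B_\rho})$. Consequently, for indices with $m_k\in\cM$,
\begin{equation}\label{eq:close}
(\widetilde F_k)\text{ is tight in }C(\overline{B_\rho}),\qquad\|F_k-\widetilde F_k\|_{C(\overline{B_\rho})}\to0\text{ in probability.}
\end{equation}

The following is a version of the derandomisation of \cite{Bo14,BW} that needs no rate in the smallness of the coefficients.

\begin{lemma}\label{lem:gauss}
In the setting of Proposition \ref{prop:red}, let $\cK$ be an infinite set of indices with $m_k\in\cM$. Suppose that, along $\cK$, $\sigma_k$ tends to the uniform measure and $(1+\nu_\ell(m_k))\|v_k\|_{\ell^\infty}\to0$ for every $\ell$. Then Berry's property holds along $\cK$.
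\end{lemma}

\begin{proof}
By \eqref{eq:close}, it suffices to show that each finite real combination $\Psi(z)=\sum_it_i\widetilde F_k(w_i)$ converges in law to $\sum_it_iF(w_i)$. We have
\[
\Psi(z)=\sum_{\xi\in\cE_m}g_\xi e^{i\xi\cdot z},\qquad g_{-\xi}=\overline{g_\xi},\qquad|g_\xi|\le C|c_\xi| .
\]
The hypothesis on $\sigma_k$ gives $\sum|g_\xi|^2\to\varsigma^2:=\sum_{i,j}t_it_jJ_0(|w_i-w_j|)$. On $\T^2=\R^2/2\pi\Z^2$,
\[
\fint_{\T^2}\Psi^\ell=\sum_{\xi_1+\dots+\xi_\ell=0}g_{\xi_1}\cdots g_{\xi_\ell} .
\]
For even $\ell$, the tuples that split into antipodal pairs contribute $(\ell-1)!!\,\varsigma^\ell+o(1)$, because those admitting two such splittings contribute $O(\sum|g_\xi|^4)=o(1)$. Every other tuple splits into minimal relations, one of which has length $i\ge3$. By the inequality of arithmetic and geometric means,
\[
\sum_{\text{minimal relations}}|g_{\xi_1}\cdots g_{\xi_i}|\le\nu_i(m)\sum_\xi|g_\xi|^i\le C\nu_i(m)\|v_k\|_{\ell^\infty}\to0 .
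\]
Hence the moments of $\Psi$ on $\T^2$ tend to those of a centred Gaussian of variance $\varsigma^2$. In particular $\Psi^\ell$ is bounded in $L^2(\T^2)$. By Proposition \ref{prop:arith} e), each of its non-constant Fourier coefficients eventually vanishes. So $\Psi^\ell$ converges weakly in $L^2(\T^2)$ to the $\ell$-th Gaussian moment. Testing against $\mathbf 1_U$ and applying the method of moments finishes the proof.
\end{proof}

\subsection{Counting nodal domains}
Ingremeau \cite{In} showed, for the Dirichlet problem, that Berry's property gives the lower bound in \eqref{eq:BS}, and the full asymptotics in analytic planar domains. For the upper bound in our setting we use instead a lower bound on the area of nodal domains. It follows from \cite[Proposition 2.4 and Lemma 3.2]{GHLS}, and we recall a direct proof.

\begin{lemma}\label{lem:count}
If Berry's property holds along $\cK$, then $\nodal_\Omega^h(k)\sim\cNS|\Omega|\mu_k$ along $\cK$.
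\end{lemma}

\begin{proof}
Let $D$ be a nodal domain of $u_k$ and let $g=u_k\mathbf 1_D\in H^1(\Omega)$. Test \eqref{eq:robin} against $g$ and use the trace inequality $\|g\|_{L^2(\partial\Omega)}^2\le C\|g\|_2\|g\|_{H^1}$. For large $k$, this gives $\|g\|_{H^1}^2\le C\mu_k\|g\|_2^2$. On the other hand,
\[
\|g\|_2^2\le|D|^{1/2}\|g\|_4^2\le C|D|^{1/2}\|g\|_2\|g\|_{H^1} .
\]
Thus $\mu_k|D|\ge c$ for some $c>0$. By the Faber--Krahn inequality, we may assume that the bounded nodal domains of $F$ also have area at least $c$.

Take $U=\Omega$, and let $D(z)$ be the nodal domain of $u_k$ containing $z$. Then
\[
\frac{\nodal_\Omega^h(k)}{|\Omega|\mu_k}=\E\,\frac1{\mu_k|D(z)|},
\]
and the random variable on the right is at most $1/c$. For $f\in C(\overline{B_\rho})$, let $D_\rho(f)$ be the component of $\{f\ne0\}\cap B_\rho$ containing $0$, which is empty if $f(0)=0$. Put
\[
\Phi^+_\rho(f)=\min\Big\{\frac1c,\frac1{|D_\rho(f)|}\Big\},\qquad\Phi^-_\rho(f)=\Phi^+_\rho(f)\,\mathbf 1\big\{\emptyset\neq\overline{D_\rho(f)}\subset B_\rho\big\} .
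\]
Then $\Phi_\rho^-(F_k)\le(\mu_k|D(z)|)^{-1}\le\Phi^+_\rho(F_k)$.

Every compact subset of $D_\rho(f)$ lies in $D_\rho(\tilde f)$ for $\tilde f$ close to $f$. So $\Phi^+_\rho$ is upper semicontinuous. Suppose next that $f$ is smooth, that $0$ is a regular value of $f$, and that $\emptyset\ne\overline{D_\rho(f)}\subset B_\rho$. Then $f$ changes sign across $\partial D_\rho(f)$. Hence, for $\tilde f$ close to $f$, the set $D_\rho(\tilde f)$ lies in a small neighbourhood of $D_\rho(f)$. It follows that $\Phi_\rho^-$ is lower semicontinuous at every smooth $f$ with $0$ as a regular value, and so at almost every $F$. All limit points of $\nodal_\Omega^h(k)/(|\Omega|\mu_k)$ along $\cK$ therefore lie between $\E\Phi^-_\rho(F)$ and $\E\Phi^+_\rho(F)$.

Let $D_F$ be the nodal domain of $F$ containing $0$. We claim that almost surely $D_F$ is bounded or has infinite area. Let $q$ be the probability that it is unbounded with area at most $A$. An unbounded domain that meets $B_\rho$ also meets $\partial B_\rho$. By stationarity and Rice's formula,
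\[
q\,|B_\rho|\le A\,\big(1+\E\,\#\{w\in\partial B_\rho:F(w)=0\}\big)=O(\rho),
\]
so $q=0$. Consequently $\E\Phi_\rho^\pm(F)\to\E|D_F|^{-1}$ as $\rho\to\infty$.

Finally, the number of nodal domains of $F$ inside $B_\rho$ is the integral, over their union, of the reciprocal of the area of the domain. Taking expectations and using stationarity, we find $\cNS=\E|D_F|^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a realisation $h_*\in C^{1,\beta}$ that satisfies Proposition \ref{prop:qe}. Two integrations by parts give $\hat h_0(n)=O(n^{-2})$. Hence $h\in H^\alpha$ for all $\alpha<s-\frac12$, and along a typical set
\[
M(h,m)=\hat h_0(0)I+\lambda M_*+O\big(R^{-2+o(1)}\big).
\]
Since $s'<(2s+2)/3$, we can choose such an $\alpha$ with $1+2\alpha/3>s'$. By Proposition \ref{prop:red}, the family $(v_k)_{m_k=m}$ is admissible for all large $m$ in a typical set.

By Proposition \ref{prop:qe}, the Ces\`aro means in $k$ of $\|v_k\|_{\ell^4}^2$ and of $|\sum_av_k(a)^2\cos(2l\theta_a)|$ tend to zero. Together with Proposition \ref{prop:arith} f), this yields a set $\cK$ of density one that satisfies the hypotheses of Lemma \ref{lem:gauss}. So Berry's property holds along $\cK$. Along this set, $|\Omega|\mu_k\sim\pi^2m_k\sim4\pi k$, and Lemma \ref{lem:count} gives the nodal count.
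\end{proof}

\section{Failure of the random wave limit for smoother Robin parameters}\label{sec:sharp}

The goal of this section is to show that the regularity in Theorem \ref{thm:main} is optimal for Berry's property, up to the endpoint $\beta=1/2$.

\begin{thm}\label{thm:sharp}
Let $h$ vanish outside $\Gamma$. Suppose that $h$ is non-constant on $\Gamma$ and belongs to $H^\alpha$ for some $\alpha>3/2$. Then no eigenbasis has Berry's property along a set of density one. In particular, this holds for every non-zero $h\in C^{1,\beta}(\partial\Omega)$ supported in $\Gamma$ with $\beta>1/2$.
\end{thm}

The last assertion follows from the first. Indeed, such an $h$ vanishes together with its derivative at the ends of $\Gamma$, so its even extension is of class $C^{1,\beta}$ and lies in $H^\alpha$ for $\alpha<1+\beta$.

The idea is that the operator in \eqref{eq:schur} is now diagonal up to $o(R^{-2})$, and that its diagonal entries have different sizes in different directions. We keep the notation of the proof of Proposition \ref{prop:red}. Fix $\kappa\in(\frac1{2\alpha},\frac13)$, and let $h_1$ be the part of $h$ with frequencies $|n|\le R^\kappa$. For $a\in S^+$ put
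\begin{equation}\label{eq:Ea}
E_a(\delta)=\sum_{1\le n\le R^\kappa}|\hat h(n)|^2(G_{a+n}+G_{a-n})+\sum_{n,n'}\hat h_1(n)\hat h_1(n-n')\hat h_1(n')G_{a+n}G_{a+n'}-e_a .
\end{equation}

\begin{lemma}\label{lem:diag}
There is $c>0$ such that, for large $m_k=m\in\cM$, $\delta=\mu_k-m$ and $a\in S^+$,
\[
\Big|\frac\pi2\delta-\hat h(0)-E_a(\delta)\Big|\,|v_k(a)|\le R^{-2-c}.
\]
\end{lemma}

\begin{proof}
We examine the three operators on the right of \eqref{eq:schur}. By \eqref{eq:omega} and the second bound in Proposition \ref{prop:arith} d), the off-diagonal entries of $PhP$ are at most $R^{-\alpha-1/2+o(1)}$. By \eqref{eq:Woff} and \eqref{eq:Wtail}, $PhGhP$ is the diagonal matrix given by the first sum in \eqref{eq:Ea}, up to $O(R^{-2-c})$.

The third operator equals $K^*hK+(GhK)^*h(1-Gh)^{-1}K$. Let $K_1=Gh_1P$. From $\alpha>3/2$, \eqref{eq:omega} and Proposition \ref{prop:arith} d), we get
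\[
\|h-h_1\|_\infty\le CR^{-\kappa},\qquad\|K_1\|\le R^{-1+o(1)},\qquad\|K-K_1\|\le R^{-1-\kappa+o(1)} .
\]
For $a\in S$ and $|n|\le2R^\kappa$ we also get $\fn_{a+n}\le R^{-1+o(1)}/\omega(n)\le R^{-1+\kappa+o(1)}$. Hence $\|Gh_1K_1\|\le R^{-2+\kappa+o(1)}$, and so $\|GhK\|\le R^{-1-\kappa+o(1)}$. The third operator is therefore $K_1^*h_1K_1+O(R^{-2-\kappa+o(1)})$. Since the elements of $S$ are more than $3R^\kappa$ apart, $K_1^*h_1K_1$ is diagonal. Its entries are given by the second sum in \eqref{eq:Ea}.
\end{proof}

For $0<\theta\le\pi/8$, let $\Sigma(\theta,X)$ be the set of lattice points $(a,b)$ with $X/2\le a^2+b^2\le X$ and argument in $[\theta,2\theta]$.

\begin{lemma}\label{lem:size}
There are constants $c_1,C_1>0$, depending only on $h$, with the following property. For each $\theta$ and all large $X$, at least $9/10$ of the points of $\Sigma(\theta,X)$ can be declared \emph{regular}, so that every regular point with $a^2+b^2\in\cM$ satisfies
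\[
\frac{c_1}{\sin^4\theta_a}-\frac{C_1}{\sin^3\theta_a}\le R^2E_a(\delta)\le\frac{C_1}{\sin^4\theta_a}\qquad\text{for all }|\delta|\le L .
\]
\end{lemma}

\begin{proof}
Fix $\kappa'\in(\kappa,1-2\kappa)$. Since $\alpha>3/2$, H\"older's inequality gives some $p<1$ with $\sum_{n\geq 1}(n|\hat h(n)|)^p<\infty$. Put $\gamma_n=|\sin(\pi na/b)|^{-1}$. We call $(a,b)$ regular if
\begin{equation}\label{eq:reg}
\dist(na/b,\Z)\ge X^{-\kappa'/2}\ \text{ for }1\le n\le X^{\kappa/2},\qquad\sum_{1\le n\le X^{\kappa/2}}n|\hat h(n)|\gamma_n\le C_0 .
\end{equation}

The set $\Sigma(\theta,X)$ fills a proportion of the box $\{1\le a\le\sqrt X,\ \theta\sqrt X/2\le b\le2\theta\sqrt X\}$ that is bounded below independently of $\theta$. For fixed $b$, as $a$ runs over a period, $na/b$ is uniformly distributed modulo one on the multiples of $\gcd(n,b)/b$. So the proportion of points of $\Sigma(\theta,X)$ with $\dist(na/b,\Z)\le t$ is at most $Ct+C_\theta nX^{-1/2}$. For large $X$, this is at most $Ct$ whenever $n\le X^{\kappa/2}$ and $t\ge X^{-\kappa'/2}$.

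Hence the first condition in \eqref{eq:reg} fails for a proportion $o(1)$ of the points, and on the remaining points the mean of $\gamma_n^p$ is bounded. The $p$-th power of the sum in \eqref{eq:reg} thus has bounded mean there. So we can choose $C_0$ independently of $\theta$ such that $9/10$ of the points are regular.

Let $(a,b)$ be regular and $1\le n\le R^\kappa$. Taylor's formula gives
\[
\zeta_\pm=b\mp\frac{na}b+O_\theta\Big(\frac{n^2}R\Big),\qquad\zeta_++\zeta_--2b=\frac1b\Big(\delta-\frac{n^2}{\sin^2\theta_a}\Big)+O_\theta\Big(\frac{n^3}{R^2}\Big).
\]
As $n^2/R=o(X^{-\kappa'/2})$, we have $\sin\pi\zeta_+\sin\pi\zeta_-=-(1+o(1))\gamma_n^{-2}$ and $|G_\pm|\le2\gamma_n/b$, uniformly in $n$. By \eqref{eq:pair},
\[
b^2(G_++G_-)=(\pi+o(1))\frac{n^2\gamma_n^2}{\sin^2\theta_a}+O\Big(\frac{n\gamma_n^2}{\sin\theta_a}\Big).
\]
Here and below the $O$-constants do not depend on $\theta$. By \eqref{eq:reg}, the last two terms of \eqref{eq:Ea} are $O(b^{-2})$. Therefore
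\[
b^2E_a(\delta)=\frac{\pi+o(1)}{\sin^2\theta_a}\sum_{1\le n\le R^\kappa}n^2|\hat h(n)|^2\gamma_n^2+O\Big(\frac1{\sin\theta_a}\Big).
\]
The sum is at most $C_0^2$. It is bounded below by a positive constant, because $\gamma_n\ge1$ and $h$ is non-constant. Since $b=R\sin\theta_a$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose that Berry's property holds along a set $\cK$ of density one. We may assume that $m_k\in\cM$ for $k\in\cK$. Take $U=\Omega$. By \eqref{eq:close}, $\widetilde F_k$ converges in law to $F$. By Zygmund's inequality \cite{Zy}, $\psi_k$ is bounded in $L^4(\T^2)$. Hence $\E\,\widetilde F_k(0)\widetilde F_k(w)\to J_0(|w|)$. Averaging over the four images of $w$ under the reflections in the axes, the left-hand side becomes
\[
\fint_{\T^2}\psi_k(z)\,\psi_k\big(z+w/\sqrt{\mu_k}\big)\,dz=\sum_{\xi}c_\xi^2\,e^{i\xi\cdot w/\sqrt{\mu_k}} .
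\]
So $\sigma_k$ tends to the uniform measure along $\cK$.

By Lemma \ref{lem:size}, there is $B>0$ such that $R^2|E_a|\le B$ at the regular points of $\Sigma_1=\Sigma(\pi/8,X)$. Moreover, we can fix $\theta$ so small that $R^2E_a\ge3B$ at the regular points of $\Sigma_2=\Sigma(\theta,X)$.

Let $n_X$ be the number of indices with $X/2\le m_k\le X$. Those in $\cK$ fall into two families: $\mathcal F_1$, where $R^2|\frac\pi2(\mu_k-m_k)-\hat h(0)|\ge2B$, and $\mathcal F_2$, where this fails. By Lemma \ref{lem:diag}, for $k\in\mathcal F_i$ the sum of $v_k(a)^2$ over the regular points $(a,b_a)$ of $\Sigma_i$ is $o(1)$.

We have $\#\Sigma_i=(q_i+o(1))n_X$, where $q_i>0$ is $2/\pi$ times the opening angle of $\Sigma_i$. Since $\sigma_k$ equidistributes, the sum of $v_k(a)^2$ over all points of $\Sigma_i$ is $q_i+o(1)$. Sum over $k\in\mathcal F_i$, and use Proposition \ref{prop:red} (ii) at each irregular point. This gives
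\[
(q_i+o(1))\,\#\mathcal F_i\le(1+o(1))\,\frac{\#\Sigma_i}{10} .
\]
Thus $\#\mathcal F_1+\#\mathcal F_2\le(\frac15+o(1))n_X$, which contradicts the assumption that $\cK$ has density one.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:arith}}
Equidistribution of lattice points on most circles goes back to K\'atai and K\"ornyei \cite{KK} and to Erd\H os and Hall \cite{EH}. The use of the largest prime factor to exclude additive relations is taken from Bombieri and Bourgain \cite{BB}. We need these facts for the weighted measure $\PX$, so we give proofs. We quote two results.
\begin{itemize}
\item The arguments of the Gaussian primes are equidistributed \cite{He}.
\item The number $\mathsf w(\xi)$ of distinct prime ideals of $\Z[i]$ dividing $\xi$ satisfies the Erd\H os--Kac theorem \cite{Li}: for $\xi$ uniform in $0<|\xi|^2\le X$, the variable $(\mathsf w(\xi)-\log\log X)/\sqrt{\log\log X}$ converges in law to a standard Gaussian.
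\end{itemize}

We identify $\Z^2$ with $\Z[i]$. The random point $\xi$ is divisible by a given $\xi_0$ with probability at most $C/|\xi_0|^2$. Hence $\PX(p^v\mid m)\le C(v+1)p^{-v}$ for every prime power $p^v$. Congruence conditions on $\xi$ to coprime moduli are asymptotically independent. We write $\mathsf d(n)$ for the number of divisors of $n$, and use $r(n),\mathsf d(n)\le C_\eps n^\eps$. In particular, a set with $O(X^{1-c})$ elements up to $X$, such as the set of squares, has $\PX$-probability $o(1)$.

\smallskip
\noindent\textbf{Step 1. Parts a) and g).}
Let $v_p(m)$ be the exponent of $p$ in $m$. Then $N=\prod_{p\equiv1\,(4)}(v_p(m)+1)$, so that
\[
|\log_2N-\mathsf w(\xi)|\le1+\sum_{p^2\mid m}v_p(m).
\]
The right-hand side has bounded mean. The Erd\H os--Kac theorem now gives g), and shows that $N=(\log X)^{\log2+o(1)}$ in probability.

By symmetry, equidistribution only concerns the averages $r(m)^{-1}\sum_{\xi\in\cE_m}(\xi/|\xi|)^{4l}$ with $l\ge1$. Such an average is multiplicative in $m$ and has modulus at most one. At a prime $p=|\varpi|^2\equiv1\pmod4$ it equals $\cos(4l\arg\varpi)$. By Hecke's theorem, $\sum1/p$ diverges over the primes for which this cosine has modulus at most $1/2$. The events $v_p(m)=1$ are asymptotically independent, with probabilities $\frac2p(1-\frac1p)^2$. So the number of these primes with $v_p(m)=1$ tends to infinity in probability, and the average tends to zero.

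\smallskip
\noindent\textbf{Step 2. Parts h) and d), and the first assertion of b).}
Suppose that $n=a-a'\ne0$ and $a^2+b^2=a'^2+b'^2\le X$, with $b,b'\ge0$. Put $l=a+a'$, so that $nl=b'^2-b^2$. There are at most $\mathsf d(|n|)\mathsf d(|l|)$ choices of $(b,b')$ if $l\neq0$, and at most $\sqrt X+1$ if $l=0$. Hence
\[
\#\{m\le X:n\in S_m-S_m\}\le C\,\mathsf d(|n|)\sqrt X\log X .
\]
The set is empty for $|n|>2\sqrt X$, so h) follows. Summing over $|n|\le16\sqrt X(\log X)^{-4}$ gives $O(X(\log X)^{-2})$ values of $m$. Since typically $N\le\log R$, this proves the first assertion of b).

By h), the second sum in d), summed over $m\le X$, is $O(X^{1/2+\eps})$. We show the same for the first sum, and then d) follows from Markov's inequality. It suffices to prove, uniformly in $n\ne0$, that
\[
\sum_{a^2+b^2\le X,\ b\ge0}\ \sum_{b'\ge0}\frac1{|t|}\le C_\eps X^{1/2+\eps},\qquad t=(a+n)^2+b'^2-a^2-b^2,
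\]
where the terms with $t=0$ are omitted. If $(a+n)^2+b'^2\ge2X$, then $t\ge(X+b'^2)/4$, and these terms contribute $O(\sqrt X)$. In the other terms, $|n|\le3\sqrt X$ and $|t|\le2X$. Fix $a$ and $t$, and let $j=n(2a+n)$. The equation $b'^2-b^2=t-j$ has $O(X^\eps)$ solutions if $t\ne j$, and $O(\sqrt X)$ solutions if $t=j$. As $|j|\ge|2a+n|$, summing over $t$ and $a$ gives $O(X^{1/2+\eps}\log X)$, which is enough.

\smallskip
\noindent\textbf{Step 3. Part c).}
Let $g$ be the distance from $m$ to the nearest other sum of two squares. For $a\notin S$, all the numbers $|a^2+b^2-m|$ with $b\ge0$ are at least $g$, and at most $1+\sqrt{2T}$ of them are at most $T$. Hence $\fn_a\le Cg^{-1/2}$.

It remains to show that $g\to\infty$ in probability. Fix $t\neq0$, and let $p\equiv3\pmod4$ be a prime not dividing $t$. The congruence $a^2+b^2\equiv-t\pmod p$ has $p+1$ solutions, all non-singular. So $v_p(m+t)=1$ with limiting probability $(1-p^{-2})/p$. These events are asymptotically independent, their probabilities have a divergent sum, and each of them prevents $m+t$ from being a sum of two squares.

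\smallskip
\noindent\textbf{Step 4. Part e) and the second assertion of b).}
Fix a small $c>0$. The mean of $\sum_{p\le X^c}v_p(m)\log p$ is $O(c\log X)$. So, outside an event of probability $O(c)+o(1)$, we can write $m=pm'$ with $p>X^c$ a prime not dividing $m'$. Then $p=\varpi\bar\varpi$, and each point of $\cE_m$ is $\varpi\xi'$ or $\bar\varpi\xi'$ with $\xi'\in\cE_{m'}$.

A relation $\xi_1+\dots+\xi_\ell=q\ne0$ reads $\varpi A+\bar\varpi B=q$, where $A$ and $B$ are sums of at most $\ell$ elements of $\cE_{m'}$. For given $A$ and $B$, this confines $\varpi$ to a line. Similarly, each element of $S$ has the form $\Rea(\varpi\xi')$. So a relation $a_1+\dots+a_4=0$ in $S$ reads $\Rea(\varpi A)=0$, with $A=\xi'_1+\dots+\xi'_4$. If $A=0$, then the $\xi_j'$, being four vectors of equal length, cancel in pairs, and so do the $a_j$. Otherwise $\varpi$ is again confined to a line.

For each $m'$ there are $O(X^\eps)$ such lines. Each contains $O(\sqrt{X/m'})$ lattice points with $|\varpi|^2\le X/m'$. The number of exceptional $m\le X$ is therefore at most
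\[
CX^\eps\sum_{m'\le X^{1-c}}\sqrt{X/m'}\le CX^{1-c/2+\eps}.
\]
We conclude by letting $X\to\infty$ and then $c\to0$.

\smallskip
\noindent\textbf{Step 5. Part f).}
Let $\mathcal D$ be the set of $n$ such that $\cE_n$ carries a minimal relation of length $\ell$ whose entries have no common factor in $\Z[i]$. Dividing a minimal relation in $\cE_m$ by its greatest common divisor, we find
\[
\nu_\ell(m)\le\sum_{n\in\mathcal D,\ n\mid m}r(n)^\ell .
\]
All prime factors of an element $n\in\mathcal D$ are congruent to $1$ modulo $4$. If $n\mid m$, then $\xi$ has a divisor of norm $n$, so $\PX(n\mid m)\le Cr(n)/n$. It thus suffices to prove that $\sum_{n\in\mathcal D}r(n)/n<\infty$.

Let $P^+(n)$ be the largest prime factor of $n$, with $P^+(1)=1$. Euler products give, for fixed $i$,
\[
\sum_{P^+(n)=p}\frac{r(n)^i}n\le\frac{C(\log p)^C}p,\qquad\sum_{P^+(n)=p,\ p^2\mid n}\frac{r(n)}n\le\frac{C(\log p)^C}{p^2} .
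\]
By the second bound, we only need to consider $n=pn'$ with $p=\varpi\bar\varpi>P^+(n')$. The relation then reads $\varpi A+\bar\varpi B=0$, with $A$ and $B$ sums of elements of $\cE_{n'}$. Both sums are non-empty because the entries have no common factor, and so both are non-zero by minimality. Hence $\varpi/\bar\varpi=-B/A$, which determines $p$. For each $n'$ there are therefore at most $2^\ell r(n')^\ell$ possible primes $p$. These $n$ contribute at most
\[
C\sum_{n'}\frac{r(n')^{\ell+1}}{n'P^+(n')}\le C+C\sum_p\frac{(\log p)^C}{p^2}<\infty .
\]
This completes the proof. \qed

\end{document}
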